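\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\title{The critical volume growth of open manifolds with nonnegative Ricci curvature and infinite Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider complete $n$-manifolds with nonnegative Ricci curvature and sectional curvature bounded from below. For $n\ge6$ we show that the critical order of volume growth for finite topological type is
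\[\alpha_n=\frac n2+\frac1{n-1}-\frac{n-2}2\sqrt{1+\frac4{(n-1)^2}}=1+\frac1{n^2}+O(n^{-3}).\]
Every smaller order forces finite topological type, and every larger order allows positive Ricci curvature with infinite Betti numbers. No noncollapsing condition is imposed. For $n=4,5$ the critical order lies in $[\alpha_n,\alpha_{n-1}]$. In particular, H. Jiang's question on quadratic volume growth has a negative answer in every dimension $n\ge4$.
\end{abstract}

\section{Introduction}

By a theorem of Gromov \cite{G}, nonnegative sectional curvature bounds the Betti numbers of a complete manifold in terms of its dimension. Sha and Yang \cite{SY} showed that positive Ricci curvature gives no such bound. Their surgery also leads to open manifolds with $\Ric\ge0$, sectional curvature bounded from below and infinite Betti numbers; see Shen and Wei \cite{SW}.

Such a manifold cannot be too small at infinity. Abresch and Gromoll \cite{AG} proved that, under these two curvature bounds, diameter growth $o(R^{1/n})$ implies \emph{finite topological type}: the manifold is homeomorphic to the interior of a compact manifold with boundary. Turning to volume, Jiang \cite{J} gave examples with $\Ric>0$, a lower sectional curvature bound, infinite Betti numbers and $\vol B_R=O(R^{2+\gamma})$, for all $n\ge4$ and $\gamma>0$. The same paper asks whether $\vol B_R=O(R^2)$ forces finite topological type. We study the quantitative problem: {\it what is the smallest order of volume growth compatible with infinite topological type?}

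For $k\ge1$ and $0\le p\le1$ let $q_k(p)$ be the nonpositive solution $q$ of
\begin{equation}\label{kasner}
p+kq=p^2+kq^2,
\end{equation}
and put
\[A_k(p)=1+p+kq_k(p),\qquad \alpha_n=A_{n-2}\Big(\frac1{n-1}\Big).\]
This is the number displayed in the abstract. Its first values are
\[\alpha_3=1.2928\ldots,\quad \alpha_4=1.1314\ldots,\quad \alpha_5=1.0729\ldots,\quad \alpha_6=1.0459\ldots\]

\begin{theorem}\label{th1}
Let $n\ge4$ and $2\le j\le n-2$. Let $\alpha>\alpha_n$ if $3\le j\le n-3$, and $\alpha>\alpha_{n-1}$ if $j=2$ or $j=n-2$. There is a complete $n$-manifold with positive Ricci curvature, sectional curvature bounded from below, $b_j=b_{n-j}=\infty$, and
\[\vol B_R(o)=O(R^\alpha).\]
\end{theorem}

\begin{theorem}\label{th2}
Let $M^n$, $n\ge4$, be a complete open manifold with nonnegative Ricci curvature and sectional curvature bounded from below. If
\[\limsup_{R\to\infty}\frac{\log\vol B_R(o)}{\log R}<\alpha_n,\]
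then $M$ has finite topological type.
\end{theorem}

Call this upper limit the \emph{order} of volume growth. Together the two theorems give

\begin{corollary}
Among complete $n$-manifolds of infinite topological type with $\Ric\ge0$ and sectional curvature bounded from below, the infimum of the orders of volume growth equals $\alpha_n$ if $n\ge6$. It lies in $[\alpha_n,\alpha_{n-1}]$ if $n=4,5$.
\end{corollary}

We do not determine the infimum for $n=4,5$, nor whether it is attained.

The exponent has a simple meaning. A change of topology at distance $t$ requires a cross section of length about $t^{1/(n-1)}$. The other $n-2$ directions may shrink. However, a metric $dt^2+\sum t^{2p_j}dx_j^2$ has $\Ric(\partial_t,\partial_t)\ge0$ only if $\sum p_j^2\le\sum p_j$, as is familiar from Kasner metrics. This limits the rate of shrinking and leads to \eqref{kasner}.

Our examples have the topology used in \cite{SY,SW,J}, but their cross sections collapse to intervals, and the surgeries take place at an endpoint. The main step towards Theorem \ref{th2} is a polynomial bound for diameter growth in terms of volume growth (Proposition \ref{width}), which needs only $\Ric\ge0$. The closest earlier result is due to Chen and Ma \cite{CM}. By comparing heat kernels at two scales, they proved that $\vol B_R=o(R^2)$ implies sublinear diameter growth unless $M$ is a cylinder. We also use an entropy with two scales, and we let the smaller scale range over powers of the larger one.

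The construction uses the following result of Perelman \cite{P} once.
\medskip

\noindent{\bf Gluing Criterion.} {\it Let two manifolds with $\Ric>0$ be glued along isometric compact boundaries. If the sum of the two second fundamental forms, taken with respect to the outward normals, is positive definite, then the metric can be smoothed near the seam so that $\Ric>0$.}

\section{The construction of the metrics}

Write $n=a+b+2$, where $\{a+1,b+1\}=\{j,n-j\}$ and $a\ge b$. There are two cases.
\begin{itemize}
\item Case I: $b\ge2$. We put $k=a+b$ and $(a_1,a_2)=(a,b)$.
\item Case II: $b=1$. We put $k=a_1=a$. The factor $S^b$ is omitted until \S\ref{round}, so $a_2=0$ before that point and $a_2=1$ afterwards.
\end{itemize}
In both cases $\alpha>\alpha_{k+2}$. Choose $p$ slightly larger than $\frac1{k+1}$, then $q<0$ slightly larger than $q_k(p)$, then $\sigma\in[\frac34,1)$, so that with $m=k\sigma$
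\begin{equation}\label{par}
1+p+kq<\alpha,\qquad 2\delta_0:=p(1-p)-k(q^2-q)>0,\qquad p(1+m)>1.
\end{equation}
There are three steps.
\begin{enumerate}[(1)]
\item We construct a manifold $Q^{k+2}$ with $\Ric>0$ whose cross sections have length of order $t^p$ and width of order $t^q$.
\item A bounded conformal change produces a definite amount of positive curvature on a sequence of balls of fixed radius. This uses the last inequality in \eqref{par}.
\item In each ball we perform a surgery, with a lower sectional curvature bound that is independent of the collapse.
\end{enumerate}

The metrics we compute with have the form $g_B+f_1^2g_{S^a}+f_2^2g_{S^b}$ over a surface $B$ of curvature $K$. The eigenvalues of the curvature operator are $K$, the eigenvalues of $-\nabla^2f_j/f_j$ on $B$, and
\[K_j=\frac{1-|\nabla f_j|^2}{f_j^2}\quad(\text{if }a_j\ge2),\qquad K_{12}=-\frac{\langle\nabla f_1,\nabla f_2\rangle}{f_1f_2}.\]
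The Ricci tensor is block diagonal, with blocks
\begin{equation}\label{ric}
\Ric_B=Kg_B-\sum_ja_j\frac{\nabla^2f_j}{f_j},\qquad
\Ric_j=-\frac{\Delta_Bf_j}{f_j}+(a_j-1)K_j+a_{3-j}K_{12}.
\end{equation}

\subsection{The construction of $Q$}

We shall choose $\ell$ large, then $\theta$ small, then $\Lambda$ large. In this subsection the constants $c,C>0$ do not depend on $t,\theta,\Lambda$.

\subsubsection{Construction of the cross sections}

Let $\mu(y)$ be smooth, even and nonincreasing on $[0,\infty)$, with $\mu=1-y^2$ near $0$ and $\mu=\sigma$ for $y\ge1$. Define a smooth odd function $\Psi$ by $y\Psi'/\Psi=\mu$ and $\Psi'(0)=1$. For some $c_0>0$ we have $\Psi\le c_0y^\sigma$ on $[0,\infty)$, with equality for $y\ge1$. Moreover
\begin{equation}\label{psi}
-\frac{\Psi''}\Psi=\frac{\mu(1-\mu)-y\mu'}{y^2}\ge\frac c{(1+y)^2}.
\end{equation}

Let $\varphi(r)>0$ be constant on an interval $[0,r_0]$ and equal to $r^\sigma$ for $r\ge\frac12$. Taking $r_0$ small, we can arrange that $\bar\mu=r\varphi'/\varphi$ satisfies $0\le\bar\mu\le\sigma$ and $br\bar\mu'\le\frac12a\sigma(1-\sigma)$. Then $br^2\varphi''/\varphi\le\frac12a\sigma(1-\sigma)$.

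Fix a smooth $F_0$ on $(0,\infty)$ with $F_0'>0>F_0''$, equal to $x^\sigma$ for $x\le1$ and to $c_2-c_1e^{-x}$ for $x\ge2$. On $(0,\ell]$ put $F=F_0-c_1e^{x-2\ell}\chi_0(x)$, where $\chi_0$ is a fixed cutoff with $\chi_0=0$ for $x\le1$ and $\chi_0=1$ for $x\ge2$. For large $\ell$ the function $F$ is strictly concave and extends evenly across $\ell$, and
\begin{equation}\label{F}
F'^2/(-FF'')\le Ce^{-x}\quad\text{on }[2,\ell],\qquad C\text{ independent of }\ell.
\end{equation}

For $t\ge1$ and $0\le x\le\ell$ put $r=t^px$, and define $\eps(t)$ by $c_0\eps^{1-\sigma}=\theta t^{q-p\sigma}$. We assume $\theta$ so small that $\eps<r_0$. Set
\[
\begin{cases}
f_1=\eps\Psi(r/\eps),\quad f_2=\theta t^{q-p\sigma}\varphi(r),& x\le1,\\
f_1=f_2=\theta t^qF(x),& x\ge\frac12.
\end{cases}
\]
Reflecting across $x=\ell$, we get smooth metrics $g_t=dr^2+f_1^2g_{S^a}+f_2^2g_{S^b}$ on $\Sigma=S^{a+1}\times S^b$. For small $\theta$,
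\begin{equation}\label{slice}
R_0:=-\sum_ja_j\frac{\partial_r^2f_j}{f_j}\ge\frac c{(r+\eps)^2},\qquad \Ric(g_t)\ge\frac c{(1+r)^2}.
\end{equation}
The first inequality follows from \eqref{psi} and the choices of $\varphi$ and $F$. In Case II the second follows from the concavity of $f_1$. The same holds in Case I for $r\le r_0$, where $f_2$ is constant. For $r\ge r_0$ in Case I we have $(1-(\partial_rf_j)^2)/f_j^2\ge c\theta^{-2}(1+r)^{-2}$, while the other terms in the sphere directions are $O((1+r)^{-2})$.

\subsubsection{Construction of the metric and its Ricci curvature}

Fix a smooth $\chi$ with $\chi(x)=x$ for $x\le1$ and $\chi(x)=0$ for $x\ge2$. On $[1,\infty)\times\Sigma$ consider
\[g=\Lambda^2N^2dt^2+t^{2p}\Big(dx+p\chi\frac{dt}t\Big)^2+f_1^2g_{S^a}+f_2^2g_{S^b},\qquad N=1+\Lambda^{-2}t^{2p-2}\nu(x),\]
again reflected across $x=\ell$. The function $\nu$ will be even about $\ell$, and a negative multiple of $x^2$ on $[0,1]$. For $x\le1$ the second term of $g$ is $dr^2$, so $g$ is smooth.

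Put $D=t\partial_t-p\chi\partial_x$. The fields $T=(\Lambda Nt)^{-1}D$ and $X=t^{-p}\partial_x$ are orthonormal. The cross sections have principal curvatures $\lambda_j=\kappa_j/(\Lambda Nt)$, with multiplicities $a_0=1,a_1,a_2$, where
\[\kappa_0=p(1-\chi'),\qquad \kappa_j=D\log f_j\quad(j=1,2).\]
For $x\le1$ these are $\kappa_0=0$, $\kappa_1=\frac{q-p\sigma}{1-\sigma}(1-\mu(r/\eps))$ and $\kappa_2=q-p\sigma$. For $x\ge1$ we have $\kappa_1=\kappa_2=q-p\chi F'/F$. Thus $\kappa_j$ and $D\kappa_j$ are bounded. Put
\[Z=\sum_{j=1}^2a_j\big(X\kappa_j+(\kappa_j-\kappa_0)X\log f_j\big),\qquad
E=\sum_{j=0}^2a_j(\kappa_j^2-\kappa_j+D\kappa_j)+\frac{2Z^2}{R_0}.\]
The identity $\Ric(T,T)=-\Delta_{g_t}N/N-\sum a_j(T\lambda_j+\lambda_j^2)$ and the Gauss and Codazzi equations give
\begin{equation}\label{comp}
\begin{aligned}
(\Lambda t)^2\Ric(T,T)&=-\nu''-\nu'\partial_x\log(f_1^{a_1}f_2^{a_2})-E+2Z^2/R_0+O(\Lambda^{-2}),\\
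\Lambda t\Ric(T,X)&=-Z+O(\Lambda^{-2}\sqrt{R_0}),\\
\Ric|_{T\Sigma}&=\Ric(g_t)+O((\Lambda t)^{-2}).
\end{aligned}
\end{equation}
In the second line we used $|Z|\le C/(r+\eps)\le C\sqrt{R_0}$ and $|XN|\le C\Lambda^{-2}t^{p-2}$.

On $[0,2]$ the function $E$ is bounded independently of $\ell$. On $[2,\ell]$ it equals $-2\delta_0+2k(p-q)^2F'^2/(-FF'')$. By \eqref{F},
\[E\le-2\delta_0+C_1e^{-x},\qquad C_1\text{ independent of }\ell.\]
Since $\int_0^\ell F^k\to\infty$ as $\ell\to\infty$, for large $\ell$ there is a smooth function $\bar E\ge-\delta_0+C_1e^{-x}$ with $\int_0^\ell\bar EF^k=0$, which is constant near $\ell$ and is a constant $\ge(1+m)C_1$ on $[0,1]$. Define $\nu$ by
\[(F^k\nu')'=-\bar EF^k,\qquad \nu(0)=\nu'(0)=0.\]
Then $\nu'(\ell)=0$, so $\nu$ extends evenly across $\ell$. On $[0,1]$ we have $\nu=-\bar Ex^2/(2+2m)$, and the $f_j$ are nondecreasing in $x$. Hence, everywhere,
\[-\nu''-\nu'\partial_x\log(f_1^{a_1}f_2^{a_2})-E\ge\delta_0.\]
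By \eqref{comp}, for large $\Lambda$ the value of $\Ric$ on the vector $\xi_1\Lambda tT+\xi_2X$ is at least $\frac12\delta_0\xi_1^2+\frac14R_0\xi_2^2$. The sphere directions are controlled by \eqref{slice}.

The sectional curvature is bounded from below. Indeed $K$, $K_{12}$ and $\nabla^2f_2/f_2$ are bounded, and $K_j\ge-\lambda_j^2$. The $TT$, $TX$ and $XX$ entries of $-\nabla^2f_1/f_1$ are respectively $O(1)$, $O((r+\eps)^{-1})$ and at least $c(r+\eps)^{-2}-C$. So this form is also bounded from below.

\subsubsection{Gluing along the boundary $t=1$}

In $g_1$ replace $S^a$ by the unit hemisphere $S^{a+1}_+$. This gives a metric on $D^{a+2}\times S^b$ with totally geodesic boundary $(\Sigma,g_1)$. For small $\theta$ it has $\Ric>0$, by the proof of \eqref{slice}. A small conformal change, with factor $1$ on the boundary, makes the boundary strictly convex. None of this depends on $\Lambda$, whereas $\lambda_j=O(\Lambda^{-1})$. So the Gluing Criterion applies for large $\Lambda$.
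\medskip

\noindent{\bf Conclusion.}\quad There is a complete metric $g$ on $Q=\R^{a+2}\times S^b$ (on $Q=\R^{a+2}$ in Case II) with $\Ric>0$ and sectional curvature bounded from below. For large $t$,
\begin{equation}\label{margin}
\Ric\ge c\big(t^{-2}\,T^\flat\otimes T^\flat+(1+r)^{-2}g_t\big),\qquad \vol(\Sigma,g_t)\le Ct^{p+kq}.
\end{equation}
From now on $\ell,\theta,\Lambda$ are fixed. We also let $x$ run over $[0,2\ell]$ and keep the notation $r=t^px$, which only weakens \eqref{margin}.

\subsection{The conformal change}

For large $i$ put $t_i=4^i$, $h=t_i^p$ and $\tau=\Lambda(t-t_i)$. In dimension $k+2$ the Ricci tensor of $e^{2w}g$ is
\begin{equation}\label{conf}
\Ric-k\nabla^2w-(\Delta w)g+O(|dw|^2).
\end{equation}
The weakest direction in \eqref{margin} is $T$, so we look for a supersolution of $Lw=k\nabla^2w(T,T)+\Delta w$.

Let $\gamma=\frac1p-1$. Then $0<\gamma<m$ by \eqref{par}, and $h^{-\gamma-2}=(ht_i)^{-1}$. Put $J=r^{a\sigma}\varphi^{a_2}$, and solve
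\[(Ju')'=2(1+m)J,\qquad u(0)=u'(0)=0.\]
The function $u(r)$ is a positive multiple of $r^2$ near $0$. At infinity $u'=2r+o(1)$ and $u''=O(1)$. For $x\le1$ we have $\Delta_{g_t}u\ge2(1+m)$, because $\mu\ge\sigma$. Define
\[\rho^2=\rho_0^2+u(r)+\frac{\tau^2}{k+1},\qquad G=\rho^{-\gamma}.\]
Thus $\rho$ is comparable to $1+r+|\tau|$. Given $\delta>0$, a large choice of the constant $\rho_0$ ensures $(k+1)(\partial_\tau\rho^2)^2+(\partial_r\rho^2)^2\le(4+\delta)\rho^2$. For small $\delta$ we obtain, in the coordinates $(\tau,r)$ on $\{x\le1\}$,
\[\big((k+1)\partial_\tau^2+\Delta_{g_t}\big)G\le-\frac\gamma2\Big(2(2+m)-\big(1+\tfrac\gamma2\big)(4+\delta)\Big)\rho^{-\gamma-2}\le-c\rho^{-\gamma-2}.\]
On $\{|\tau|\le h,\ x\le1\}$ the left side differs from $LG$ by $o(1)\rho^{-\gamma-2}$ as $i\to\infty$, since $N\to1$ and $|dN|+|\lambda_j|=O(1/t)$. On this set we also have $\rho|dG|+\rho^2|\nabla^2G|\le C\rho^{-\gamma}$.

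Let $G_i$ be $G$ times a fixed cutoff function of $\rho/h$, equal to $1$ near $0$ and chosen so that $G_i$ is supported in $\{|\tau|<h,\ x<1\}$. The cutoff causes an error $O((ht_i)^{-1})$ in $LG_i$. To absorb it, put
\[\zeta_i=-\frac{C_2}{t_i}\,\chi_1(\tau/t_i)\sqrt{h^2+\tau^2},\]
where $\chi_1\ge0$ is supported in $[-\frac12,\frac12]$ and equals $1$ near $0$. Then $\zeta_i=O(1)$, $\partial_\tau\zeta_i=O(t^{-1})$ and
\[\partial_\tau^2\zeta_i=-\frac{C_2\chi_1h^2}{t_i(h^2+\tau^2)^{3/2}}+O(t^{-2}).\]
Let $\Pi$ be the function $\chi_1h^2t_i^{-1}(h^2+\tau^2)^{-3/2}$, increased by $\rho^{-\gamma-2}$ on $\{|\tau|\le h\}$. For large $C_2$, the function $w_i=G_i+\zeta_i$ satisfies
\[Lw_i\le-c\Pi+Ct^{-2},\qquad |\nabla^2w_i|+|dw_i|^2\le C(\Pi+t^{-2})\le C(1+r)^{-2}.\]
The $w_i$ are uniformly bounded and have disjoint supports. Put $w=\eta\sum_iw_i$, where the sum runs over large $i$ and $\eta>0$ is small.

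Add the change \eqref{conf} to the lower bound \eqref{margin}. The resulting form has $TT$ entry at least $c(t^{-2}+\eta\Pi)$, and is at least $c(1+r)^{-2}$ on $T\Sigma$. The squares of its mixed entries are at most
\[C\eta^2(\Pi+t^{-2})^2\le C\eta\,(t^{-2}+\eta\Pi)(1+r)^{-2}.\]
It is therefore positive definite for small $\eta$, which we now fix.
\medskip

\noindent{\bf Conclusion.}\quad The metric $e^{2w}g$ is uniformly equivalent to $g$, has $\Ric>0$, and has sectional curvature bounded from below. On bounded sets of $(\tau,r)$, the function $w$ converges in $C^2$ to $w_\infty=\eta G$ as $i\to\infty$. This limit has a nondegenerate maximum at $\tau=r=0$.

\subsection{The construction of round balls}\label{round}

In Case II we now take the product with a circle. Its constant radius $f_2$ will be chosen in \S\ref{neck}.

Near $\tau=r=0$ we describe the metric by three $O(a+1)$-invariant data on a ball in $\R\times\R^{a+1}$. They are a smooth metric $\hat g=g_B+\hat f^2g_{S^a}$ and positive functions $\eps,f_2$, and they determine $f_1=\eps\Psi(\hat f/\eps)$. At present
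\[\hat g=e^{2w}(N^2d\tau^2+dr^2+r^2g_{S^a}),\]
and the factor $e^w$ is absorbed into $\eps$, and in Case I into $f_2$. The expression $\eps\Psi(\hat f/\eps)$ is concave and homogeneous of degree one in $(\hat f,\eps)$. So on $B$, with $\mu=\mu(\hat f/\eps)\in[\sigma,1]$,
\begin{equation}\label{hom}
\frac{df_1}{f_1}=\mu\frac{d\hat f}{\hat f}+(1-\mu)\frac{d\eps}\eps,\qquad
\frac{\nabla^2f_1}{f_1}\le\mu\frac{\nabla^2\hat f}{\hat f}+(1-\mu)\frac{\nabla^2\eps}\eps.
\end{equation}

Suppose that $\hat g$ converges in $C^2$ as $i\to\infty$, and that $\log\eps$ and $\log f_2$ do so up to additive constants. Suppose also that $\eps\to0$, and that $f_2\to0$ in Case I. Then
\begin{equation}\label{large}
\text{the sectional curvature is }\ge-C,\qquad \Ric_j\to+\infty\text{ uniformly if }a_j\ge2.
\end{equation}
Indeed, $-\nabla^2\hat f/\hat f$ is part of the curvature of $\hat g$, and $\langle\nabla\log\hat f,\nabla\log f_2\rangle$ is part of the $\hat g$-Hessian of $\log f_2$. By \eqref{ric} and \eqref{hom} it remains to see that $K_j\to+\infty$. This is clear for $K_2$. For $K_1$, put $y=\hat f/\eps$. Since $|\nabla\hat f|\le1+C\hat f^2$ and $f_1\to0$,
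\[|\nabla f_1|\le\Psi'(y)(1+C\hat f^2)+C(1-\mu)f_1\le1-c\min(y^2,1).\]
Hence $K_1\ge c/\max(\eps,f_1)^2$, which proves \eqref{large}.

Assume in addition that $\hat g$ has positive sectional curvature and that $\eps,f_2$ are concave, with $f_2$ constant in Case II. Then \eqref{ric}, \eqref{hom} and \eqref{large} give $\Ric>0$ for large $i$, except along the circle of Case II. We make three changes that preserve these assumptions.

First, $\hat g$ converges to $e^{2w_\infty}g_{\rm Eucl}$. Up to constant factors, $\eps$ converges to $e^{w_\infty}$, and so does $f_2$ in Case I. On a small fixed ball the limit metric has positive curvature and $e^{w_\infty}$ has negative definite Hessian. These conditions are open in $C^2$. Using a fixed cutoff, we may therefore assume that on a smaller ball the data equal their limits, up to the constant factors.

Second, in $\eps$ and $f_2$ we compose $e^{w_\infty}$ with a concave nondecreasing function. We take this function to be the identity up to a level just below the maximum, and constant near the maximum. Now $\eps$ and $f_2$ are constant near the origin.

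Third, let $\xi$ be the Euclidean coordinate, and choose $\kappa>0$ with $w_\infty\le w_\infty(0)-2\kappa|\xi|^2$ near $0$. In $\hat g$ replace $w_\infty$ by a regularized minimum of $w_\infty$ and $w_\infty(0)-\delta^2-\log(1+\kappa|\xi|^2)$. The change is confined to $|\xi|\le C\delta$. There the Euclidean Hessian is at most $-c$ and the gradient is $O(\delta)$, so the curvature stays positive for small $\delta$.
\medskip

\noindent{\bf Conclusion.}\quad For all large $i$ there is a ball on which $\eps,f_2$ are constant and
\[\hat g=ds^2+\psi(s)^2g_{S^{a+1}},\qquad \psi'^2=1-\bar K\psi^2,\qquad \hat f=\psi\sin\vartheta.\]
Here $\vartheta$ is a polar angle on $S^{a+1}$. The radius of the ball and the constant $\bar K>0$ are independent of $i$.

\subsection{The construction of $(S^{a+1}\times D^{b+1})_i$}\label{neck}

We use a neck of Schwarzschild type, as in \cite{SY}. We shall construct functions $\psi(s),v(s)$ independent of $i$. At $s=0$ the function $\psi$ will be even and positive, and $v$ will be odd with $v'(0)=1$. At the outer end $\psi'^2=1-\bar K\psi^2$ and $v$ is constant. We keep the constant $\eps$ and the formula for $f_1$.

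In Case I put $f_2=\eps_2\Psi(v/\eps_2)$ and $\mu_2=\mu(v/\eps_2)$. The constant $\eps_2$ is chosen to match the outer value of $f_2$, so $\eps_2\to0$. In Case II put $f_2=v$ and $\mu_2=1$, which fixes the radius of the circle. This defines smooth metrics on $S^{a+1}\times D^{b+1}$. Since $\sigma\ge\frac34$, in both cases
\begin{equation}\label{mu2}
\tfrac12(1+b)\le b\mu_2\le b.
\end{equation}
We have $f_2'/f_2=\mu_2v'/v$ and $f_2''/f_2\le\mu_2v''/v$. Statement \eqref{large} remains true, with $K_2$ estimated in the same way as $K_1$. Put
\begin{gather*}
P_1=-(1+a\mu)\frac{\psi''}\psi-b\mu_2\frac{v''}v,\qquad
P_2=-\frac{\psi''}\psi+a\mu\frac{1-\psi'^2}{\psi^2}-b\mu_2\frac{\psi'v'}{\psi v},\\
P_3=-\frac{v''}v-(1+a\mu)\frac{\psi'v'}{\psi v}.
\end{gather*}
By \eqref{ric} and \eqref{hom}, $\Ric_B\ge\operatorname{diag}(P_1,P_2)$. In Case II, $\Ric_2=P_3$. If $a=1$ and $|\psi'|\le1$, then $\Ric_1\ge\mu P_2$.

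\subsubsection{Construction of $\psi$ and $v$}

Let $\beta=2a\sigma/(1+b)$, and let $Y(\psi)=1-(\delta/\psi)^\beta-\psi^2$ for a small $\delta>0$. Solve $\psi''=Y'(\psi)/2$ with $\psi'(0)=0$, starting at the first zero of $Y$. Then $\psi'^2=Y(\psi)$. Put $v=\psi'/\psi''(0)$. With $z=\delta^\beta\psi^{-\beta-2}$,
\[\frac{\psi''}\psi=\frac{\psi'v'}{\psi v}=\frac{\beta z}2-1,\qquad -\frac{v''}v=\frac{\beta(\beta+1)z}2+1,\qquad \frac{1-\psi'^2}{\psi^2}=z+1.\]
Where $\mu=\sigma$, inequality \eqref{mu2} gives
\[P_1\ge1+\frac{\beta z}2\big(b\mu_2(\beta+1)-1-a\sigma\big)\ge1,\qquad P_2\ge1+z\Big(a\sigma-\frac\beta2(1+b\mu_2)\Big)\ge1.\]
In Case II we have $P_3=P_1$.

Let $s_*$ be the first point where $Y$ attains its maximum. There $\psi''=v'=0$ and $v''<0$. So we can fix $s_1<s_2<s_*$ such that $P_1,P_2,P_3\ge c>0$ on $[s_1,s_*]$ for every $\mu\in[\sigma,1]$.

Near $s_*$ replace $v'$ by $\Theta(v')$. Here $\Theta$ is smooth and convex, $\Theta(y)=\max(y,0)$ for $|y|\ge\delta'$, and $\Theta'(0)=\frac12$. The new $v$ is concave and becomes constant just after $s_*$. On the modified interval it satisfies $0\le v'\le\delta'$ and $-v''\ge cv'/\delta'$. It also satisfies $-v''\ge c$ for $s\le s_*$, while $\psi''<0$ for $s>s_*$. Hence for small $\delta'$ we have $P_1,P_2>0$ and $P_3\ge0$ there, for every $\mu\in[\sigma,1]$.

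Once $v$ is constant, these inequalities only require $Y'<0$ and $0<Y<1$. As $\delta\to0$ we have $\psi(s_*)\to0$ and $\max Y\to1$. So for small $\delta$ we can continue $Y$ with these properties until it agrees with $1-\bar K\psi^2$, inside the given round ball.

\subsubsection{Ricci curvature near the axis}

On $\{s\le s_2\}$ we now have $\Ric\ge c>0$, uniformly in large $i$, except possibly on the thin set $\{s\le s_1,\ \hat f\le\eps\}$. On that set $\Ric\ge-C_3$ by \eqref{large}. One more conformal change removes the exception.

Let $\chi_2(s)$ be a cutoff equal to $1$ for $s\le s_1$ and to $0$ for $s\ge s_2$. Given $\delta''>0$, choose $\chi_3:[0,\infty)\to[0,1]$ equal to $1$ near $0$, supported in $[0,\delta'']$, and with $|y\chi_3'(y)|\le\delta''$. Put
\[\omega(y)=2C_3\int_y^\infty y'\chi_3(y')\,dy',\qquad \bar w=\chi_2(s)\,\omega(\hat f).\]
This function is smooth, and $|d\bar w|=O(\delta'')$. Up to errors $O(\delta'')$ that are uniform in $i$, its Hessian is $\chi_2\omega''d\hat f^2$ on $B$, $\mu\chi_2\omega'/\hat f$ on $S^a$, and zero on $S^b$. Now $\omega'\le0$, $\omega''\le2C_3\delta''$ and $|\nabla\hat f|^2=1+O(\hat f^2)$. Thus $\nabla^2\bar w\le C\delta''$ everywhere, and $\Delta\bar w\le-2C_3+C\delta''$ where $\chi_2=\chi_3=1$.

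By \eqref{conf}, used in dimension $n$, the factor $e^{2\bar w}$ lowers the Ricci tensor by at most $C\delta''$. It raises it by at least $2C_3-C\delta''$ where $\chi_2=\chi_3=1$. Fix $\delta''$ small. For large $i$ the latter region contains the exceptional set, because $\eps\to0$. We conclude that $\Ric>0$ on $\{s\le s_2\}$, and the sectional curvature is still uniformly bounded from below.

\subsection{Ricci curvature, Betti numbers and volume growth}

Performing the surgery for all $i\ge i_0$, with $i_0$ large, gives a complete manifold
\[M=\Big(\big(\R^{a+2}\setminus\coprod_{i\ge i_0}D^{a+2}_i\big)\times S^b\Big)\cup\coprod_{i\ge i_0}(S^{a+1}\times D^{b+1})_i\]
with sectional curvature bounded from below. In Case I it has $\Ric>0$.

In Case II we make the Ricci curvature strictly positive by the method of Ehrlich \cite{E}. Outside the sets $\{s\le s_2\}$, the manifold is a warped product $Q'\times_{f_2}S^1$ with $Q'$ connected. Its Ricci tensor is positive along $Q'$. Also $\Delta_{Q'}f_2\le0$, with strict inequality on a nonempty open set $U$. Cover $Q'$ by the interiors of countably many embedded closed balls $\{|\xi|\le1\}$ whose centres lie in $U$. For large $\lambda$, the function $-\exp(-\lambda/(1-|\xi|^2))$ has negative Laplacian in the open ball, outside a compact subset of $U$. Extend these functions by zero and add them to $f_2$ with sufficiently small positive coefficients. Then $\Delta_{Q'}f_2<0$, and the other curvature conditions persist. So $\Ric>0$.

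For $l>i_0$ take an arc from $\partial D_l$ to $\partial D_{i_0}$. Its product with $S^b$, closed up by two discs $\{\mathrm{pt}\}\times D^{b+1}$, is a $(b+1)$-sphere. For $i>i_0$ its intersection number with $(S^{a+1}\times\{0\})_i$ is $\pm\delta_{il}$. As $M$ is orientable, $b_{a+1}(M)=b_{b+1}(M)=\infty$.

Finally, the surgeries take place at $t=4^i$, in regions of uniformly bounded diameter and volume. Elsewhere the metric is uniformly equivalent to $g$, or to its product with the circle. Hence $B_R(o)\subset\{t\le CR\}$, and \eqref{margin} gives $\vol B_R(o)=O(R^{1+p+kq})$. By \eqref{par}, Theorem \ref{th1} is proved.\qed

\section{The lower bound for the volume growth}

From now on $M^n$, $n\ge3$, is complete and open with $\Ric\ge0$. We write $V(x,r)=\vol B_r(x)$ and fix a ray $\gamma$ from $o$. Apart from $q_k$ and $A_k$, earlier notation is released. Recall the Calabi--Yau inequality $V(x,R)\ge c(R/r)V(x,r)$ for $r\le R$.

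\subsection{Limit spaces and an entropy inequality}

A \emph{limit} means a pointed measured Gromov--Hausdorff limit of spaces $(M,r_i^{-1}d,\vol/V(x_i,r_i),x_i)$. We use the following known facts.
\begin{enumerate}[(F1)]
\item A limit that contains a line is a metric measure product $\R\times Y$. At almost every point of a limit, the blow-ups converge to $\R^k$ with normalized Lebesgue measure \cite{CC1,CC2}. The integer $k$ does not depend on the point \cite{CN}, and we call it the dimension. A noncompact limit of dimension one is a line or a half-line \cite{KL}.
\item A harmonic map $v:B_r(y)\to\R^2$ is \emph{$\eps$-splitting} if $|\nabla v|\le C(n)$ and the averages of $|\langle\nabla v_j,\nabla v_l\rangle-\delta_{jl}|$ and $r^2|\nabla^2v|^2$ are at most $\eps$. Such a map exists if $(M,r^{-1}d,y)$ is close enough to some $\R^k$ with $k\ge2$. Conversely, suppose that a map is $\eps$-splitting on all the balls $B_{r'}(y)$ with $r'\le r/\eps$. If $\eps$ is small, then $(M,r^{-1}d,y)$ is close in the measured sense to a product $\R^2\times Y$. See \cite{CC1,CC2,ChN}.
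\item Given $L,\eps>0$ there is $c>0$ with the following property. If $s,s'\in[R/L,LR]$, $|s-s'|\le cR$ and $r\le cR$, then $d_{GH}(B_r(\gamma(s)),B_r(\gamma(s')))\le\eps r$ \cite{CN}.
\end{enumerate}

Let $H_t$ be the heat kernel and $\nu_t=H_t(o,\cdot)\vol$. Put
\[\mathcal N(R,a)=\int\log\frac{V(o,R)}{V(x,R^a)}\,d\nu_{R^2}(x).\]
The next inequality is the general form of $\sum p_j^2\le\sum p_j$. It is proved in Appendix \ref{app}.

\begin{proposition}\label{entropy}
For every $q\le0$, as $R\to\infty$,
\[2\int_q^1\mathcal N(R,a)\,da\le(1-2q)\log V(o,R)+nq^2\log R+o(\log R).\]
\end{proposition}

\subsection{Volume growth and diameter growth}

\begin{lemma}\label{two}
Let $R_i\to\infty$ and $0<p\le1$. Suppose that for each $L>1$ there are radii $h_i\le R_i$ with $\liminf\log h_i/\log R_i\ge p$, such that every limit of $(M,h_i^{-1}d,x_i)$ with $R_i/L\le d(o,x_i)\le LR_i$ has dimension at least two. Then
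\[\liminf_{i\to\infty}\frac{\log V(o,R_i)}{\log R_i}\ge A_{n-2}(p).\]
\end{lemma}

\begin{proof}
Fix $L$, $0<\delta<1$ and $a<p$, and put $r_i=R_i^a$. We claim that
\begin{equation}\label{decay}
V(y,r_i)\le(r_i/h_i)^{2-\delta}V(y,h_i)
\end{equation}
holds on a proportion $1-o(1)$ of $B_{h_i}(x_i)$, for every sequence $x_i$ in the annulus. This is the usual maximal function argument (compare \cite{KW}).

Pass to a limit. By (F1) and Vitali's theorem, all but an arbitrarily small part of its unit ball is covered by finitely many disjoint, almost Euclidean balls. By (F2), the doubles of the corresponding balls in $M$ carry $\eps$-splitting maps. By the weak maximal inequality, for $y$ outside a proportion $C\sqrt\eps$ of these balls, the map is $\sqrt\eps$-splitting on $B_r(y)$ for all $r\le ch_i$. In $\R^2\times Y$, halving the radius of a ball divides its measure by at least $4$. So for small $\eps$, (F2) gives $V(y,r/2)\le2^{-2+\delta/2}V(y,r)$ for all $r\le c'h_i$, with $c'$ independent of $i$. Since $r_i/h_i\to0$, iteration proves the claim.

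Cover the annulus by balls of radius $h_i$ with bounded overlap, and use the Gaussian bounds \eqref{gauss}. Then \eqref{decay} holds on the annulus outside a set of $\nu_{R_i^2}$-measure $o(1)$. The complement of the annulus has small $\nu_{R_i^2}$-measure when $L$ is large. Moreover $\mathcal N(R,1)=O(1)$. Apply the Calabi--Yau inequality between $h_i$ and $R_i$ where \eqref{decay} holds, and between $r_i$ and $R_i$ elsewhere. Letting $\delta\to0$ and $L\to\infty$, we get
\[\liminf_{i\to\infty}\frac{\mathcal N(R_i,a)}{\log R_i}\ge(1-a)+(p-a)_+.\]
For $p\le a\le1$ this follows from the Calabi--Yau inequality alone. Also $\mathcal N\ge-C$ for $a\le1$.

Let $\alpha$ be the lower limit in the statement. Fatou's lemma and Proposition \ref{entropy} give
\[(1-q)^2+(p-q)^2\le(1-2q)\alpha+nq^2.\]
Take $k=n-2$ and $q=q_k(p)$. By \eqref{kasner},
\[(1-2q)(\alpha-1)\ge p^2-2pq-kq^2=(1-2q)(p+kq).\qedhere\]
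\end{proof}

\begin{proposition}\label{width}
Let $0<p\le1$, and suppose that the order of volume growth of $M$ is less than $A_{n-2}(p)$. Then either $M$ is the product of $\R$ with a closed manifold, or $d(x,\gamma)=O(d(o,x)^{p'})$ for some $p'<p$.
\end{proposition}

\begin{proof}
The order is less than $2=A_{n-2}(1)$. So if $M$ contains a line, its other factor is compact. Assume that $M$ contains no line.

We first show that $d(x,\gamma)=o(d(o,x))$, which also follows from \cite{CM}. By Lemma \ref{two} with $p=1$ and $h_i=R_i$, every blow-down at $o$ is a line or a half-line. We now argue as in \cite{HH}. Suppose that the base point of such a blow-down is an interior point. Then there are minimizing segments at distance $d_i=o(R_i)$ from $o$, whose endpoints are at distance at least $cR_i$ from $o$. Since $M$ contains no line, $d_i\to\infty$. A blow-down along $d_i$ contains a line that misses the base point, which is impossible. Thus every blow-down is a half-line based at its endpoint, and the assertion follows.

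If the proposition fails, there are points $z_i$ with $R_i=d(o,z_i)\to\infty$ and $d(z_i,\gamma)\ge R_i^{p-o(1)}$. Given $L$, let $h_i$ be the maximum of $d(\cdot,\gamma)$ on $\{R_i/L\le d(o,\cdot)\le LR_i\}$. Then $R_i^{p-o(1)}\le h_i=o(R_i)$. For $s_i\in[R_i/2L,2LR_i]$, every limit of $(M,h_i^{-1}d,\gamma(s_i))$ has the form $\R\times Y$. If $\gamma(s_i)$ is the foot of a point that realizes $h_i$, then $Y$ is not a point.

When $Y$ is not a point, each small ball of radius $r$ in $\R\times Y$ contains a flat half-disc of radius $r$. Such a ball is not $r/100$-close to an interval. By (F3), the property that $Y$ is not a point therefore passes from $s_i$ to any $s_i'$ with $|s_i-s_i'|\le cR_i$. After finitely many steps it holds for all sequences $s_i$. Every point of the annulus lies within $h_i$ of some such $\gamma(s_i)$. So Lemma \ref{two} applies and contradicts the hypothesis.
\end{proof}

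\subsection{Critical points of the distance function}

The excess estimate of \cite{AG} gives the next lemma for $p'<1/n$. We reach $1/(n-1)$ by superposing its barrier along a segment.

\begin{lemma}\label{crit}
Let $n\ge4$, $0<p'<\frac1{n-1}$, and let the sectional curvature be at least $-1$. If $z$ is a critical point of $d(o,\cdot)$ and $R=d(o,z)$ is large, then $d(z,\gamma)>R^{p'}$.
\end{lemma}

\begin{proof}
Let $b=\lim_{t\to\infty}(t-d(\cdot,\gamma(t)))$ and $e=d(o,\cdot)-b$. The function $e$ is nonnegative and $2$-Lipschitz, and it vanishes on $\gamma$. It satisfies $\Delta e\le(n-1)/d(o,\cdot)$ in the barrier sense. From each point there issues a $b$-ray, that is, a ray on which $b$ grows at unit speed. Along such a ray $e$ does not increase.

Toponogov's theorem at $z$ gives $\cosh t\le\cosh R\,\cosh d(z,\gamma(t))$. Hence $e(z)\ge R-\log\cosh R\ge\frac12$. Suppose that $d(z,\gamma)\le h:=R^{p'}$. On a shortest segment from $z$ to $\gamma$ choose $x$ with $e(x)=\frac12$. Let $m(r)$ be the minimum of $e$ on $\bar B_r(x)$. Then $m(\frac18)\ge\frac14$ and $m(h)=0$.

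Fix an integer $L\ge2$. For $r\le h$, let $y_j$, $1\le j\le L$, be the point at distance $jr$ from $x$ on a fixed segment from $x$ to $o$. We claim that there is $r_0(L)$ such that, for large $R$,
\begin{equation}\label{tube}
e\ge m(r)\quad\text{on }\Omega=\bigcup_jB_{r/2}(y_j),\qquad\text{if }r_0\le r\le h.
\end{equation}
Consider any sequence of such configurations with $r\to\infty$, rescaled by $r^{-1}$. Since $e(x)/r\to0$ and $R/r\to\infty$, the segment and a $b$-ray from $x$ converge to the two halves of a line. So the limit is $\R\times Y$. The limit of $(b-b(x))/r$ is $1$-Lipschitz and has unit slope along this line, so it is the $\R$-coordinate. Hence $b$-rays converge to rays parallel to $\R$. It follows that every $b$-ray starting in $\Omega$ meets $B_r(x)$ once $r$ is large. This proves \eqref{tube}.

For $\varrho>0$ define $G$ on $(0,\varrho]$ by $G''+\frac{n-1}sG'=1$ and $G(\varrho)=G'(\varrho)=0$, and extend it by zero. Then $G'\le0$ and $G(s)\le C\varrho^ns^{2-n}$. Also $G(s)\ge c\varrho^2$ for $s\le\frac23\varrho$. Take $\varrho=3Lr$ and $\Phi=\sum_jG(d(y_j,\cdot))$. By Laplacian comparison, $\Delta\Phi\ge1$ in the barrier sense on $\{\Phi>0\}\setminus\Omega$. Since $\sum j^{2-n}<\infty$,
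\[\Phi\le C_4L^nr^2\quad\text{outside }\Omega,\qquad \Phi\ge cL^3r^2\quad\text{on }\bar B_{Lr}(x),\]
with constants depending only on $n$. Put $\lambda=m(r)/(C_4L^nr^2)$. If $\lambda>2n/R$, the maximum principle and \eqref{tube} give $e\ge\lambda\Phi$ outside $\Omega$. Thus, for $r_0\le r\le h$,
\begin{equation}\label{iter}
m(Lr)\ge c(n)L^{3-n}m(r)\qquad\text{provided that }m(r)>2nC_4L^nr^2/R.
\end{equation}
The same comparison with the single ball $B_{1/8}(x)$ and $\varrho=2r_0$ gives $m(r_0)\ge c(n,r_0)>0$ for large $R$.

Choose $\delta>0$ with $p'(n-1+\delta)<1$, and then $L$ with $c(n)\ge L^{-\delta}$. By induction,
\[m(r)\ge c(n,r_0)(r/r_0)^{3-n-\delta}\qquad\text{for }r=L^lr_0\le Lh.\]
The proviso in \eqref{iter} holds at each step because $h^{n-1+\delta}=o(R)$. This contradicts $m(h)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Rescale so that the sectional curvature is at least $-1$, and apply Proposition \ref{width} with $p=\frac1{n-1}$. The product of $\R$ with a closed manifold has finite topological type. In the other case Lemma \ref{crit}, used with a slightly larger $p'<p$, shows that $d(o,\cdot)$ has no critical points outside a compact set. The isotopy lemma for distance functions \cite{G,AG} then gives finite topological type.
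\end{proof}

\appendix
\section{The proof of the entropy inequality}\label{app}

With $d=d(x,y)$, we use the standard estimates \cite{LY,D,Ko}
\begin{equation}\label{gauss}
\begin{gathered}
H_t\ge\frac{c\,e^{-d^2/3t}}{V(x,\sqrt t)},\qquad H_t+\sqrt t\,|\nabla H_t|+t|\Delta H_t|\le\frac{Ce^{-d^2/5t}}{V(x,\sqrt t)},\\
\sqrt t\,|\nabla\log H_t|\le C(1+d/\sqrt t).
\end{gathered}
\end{equation}
Under measured convergence, heat kernels converge locally uniformly \cite{AHT} and strongly in $H^{1,2}$ \cite[Theorem 2.19]{AHPT}. Put
\[t=e^{2\tau},\qquad u=H_t(o,\cdot),\qquad X=-2t\nabla\log u,\qquad B=\nabla X.\]
Then $B$ is symmetric and $\partial_\tau u=-\dv(uX)$.
\medskip

\noindent{\bf Claim 1.}\quad With $T=\log R$,
\[\int_0^T\!\!\int\tr B\,d\nu_t\,d\tau=\log V(o,R)+O(1),\qquad \int_0^T\!\!\int|B|^2d\nu_t\,d\tau\le\log V(o,R)+O(1).\]

\noindent{\it Proof of Claim 1.}\quad This is the usual entropy computation (see \cite{Ni}). Let $S=-\int u\log u$. By \eqref{gauss}, $S=\log V(o,\sqrt t)+O(1)$, and $\partial_\tau S=2t\int|\nabla u|^2/u$ is bounded. Bochner's formula gives
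\[(\Delta-\partial_t)\frac{|\nabla u|^2}u\ge2u|\nabla^2\log u|^2.\]
Integrate this against the cutoff functions of \cite{CC1}, whose Laplacians tend to zero uniformly. We find $\partial_\tau^2S\le2\partial_\tau S-2\int|B|^2d\nu_t$ in the sense of distributions. In particular $B\in L^2(\nu_t)$ for almost every $t$, and for these $t$ we have $\partial_\tau S=\int\tr B\,d\nu_t$. Integration in $\tau$ proves the claim.\qed
\medskip

From now on $s=c_0t^a$, where $t\ge1$, $q\le a\le1$, and $c_0=c_0(n)$ is small. Convergence \emph{in probability} refers to $t\to\infty$, with $(z,a)$ distributed according to $\nu_t\otimes da/(1-q)$.
\medskip

\noindent{\bf Claim 2.}\quad The pointed measured distance from $(M,s^{-1/2}d,z)$ to the set $\{\R^1,\dots,\R^n\}$ tends to zero in probability.
\medskip

\noindent{\it Proof of Claim 2.}\quad We average over scales, as in the theory of tangent measures \cite{Pr}. Let $\mathcal X$ be the compact space of all limits, with a metric inducing its topology. Let $\beta$ be the distance in $\mathcal X$ to the Euclidean spaces, and write $\beta(z,r)$ for its value at $(M,r^{-1}d,z)$. For $0<\lambda<1$ and $(Z,z)\in\mathcal X$, let $\beta_\lambda(Z,z)$ be the average of $\beta(\lambda^{-1}Z,y)$ over $y\in B_1(z)$. The functions $\beta_\lambda$ are continuous and uniformly bounded. By (F1) they tend to zero pointwise as $\lambda\to0$.

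For $f\ge0$ and $r\le\sqrt t$, Fubini's theorem, volume doubling and \eqref{gauss} give
\begin{equation}\label{fub}
\int_{B_{L\sqrt t}(o)}f\,d\nu_t\le C_L\int\Big(\frac1{V(z,r)}\int_{B_r(z)}f\Big)d\nu_t(z).
\end{equation}
Take any sequence $t\to\infty$ along which the laws of $(M,s^{-1/2}d,z)$ converge to a probability measure $\mathbf P$ on $\mathcal X$. Replacing $\sqrt s$ by $\lambda\sqrt s$ amounts to shifting $a$ by $2\log\lambda/\log t=o(1)$. So the means of $\beta(z,\sqrt s)$ and $\beta(z,\lambda\sqrt s)$ have the same upper limit. By \eqref{fub}, this upper limit is at most $C_L\int\beta_\lambda\,d\mathbf P+Ce^{-L^2/6}$. Let $\lambda\to0$, and then $L\to\infty$.\qed
\medskip

Put $K_s(z)=H_s(z,z)$ and
\[\kappa=-2s\,\partial_s\log K_s,\qquad P(z)=\frac{2s}{K_s(z)}\int d_zH_{s/2}(x,z)\otimes d_zH_{s/2}(x,z)\,dx.\]
Thus $P\ge0$ is a normalization of the pull-back metric of \cite{AHPT}, whose divergence was exploited in \cite{BGHZ}. By \eqref{gauss}, the quantities $P$, $\kappa$ and $\sqrt s\,|\nabla\log K_s|$ are bounded. Differentiating $K_s=\int H_{s/2}^2$ gives $s\Delta K_s/K_s=\tr P-\kappa$. Let $\bar P$ be obtained from $P$ by truncating its eigenvalues at $1$. Then
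\begin{equation}\label{proj}
|P-\bar P|+|\tr P-\kappa|\to0\quad\text{in probability}.
\end{equation}
To see this, suppose that $(M,s^{-1/2}d,z)$ converges to $\R^k$. Then $\kappa\to k$ locally uniformly, since $K_s$ converges and is convex in $s$. Each $\tr P^l$ is a normalized integral of products of functions $\langle\nabla H_{s/2}(x,\cdot),\nabla H_{s/2}(x',\cdot)\rangle$. By strong $H^{1,2}$ convergence and \eqref{gauss}, it converges in mean on the unit ball to its Euclidean value $k$. Hence $|P^2-P|^2$ and $\tr P-\kappa$ tend to zero in mean on that ball. Claim 2 and \eqref{fub} now give \eqref{proj}.
\medskip

\noindent{\bf Claim 3.}\quad There are symmetric tensors $W=W_{t,a}$ such that, for almost every $t$,
\[\int(X\log K_s+\dv X)\,d\nu_t=\int\langle B,W\rangle\,d\nu_t,\]
and $\int_q^1\!\int|W-\bar P|^2d\nu_t\,da\to0$ as $t\to\infty$.
\medskip

\noindent{\it Proof of Claim 3.}\quad First let $X$ be any compactly supported field, and let $B$ be the symmetric part of $\nabla X$. Fix $x$. For $0<\sigma<s$ put $\phi=H_\sigma(x,\cdot)$ and $\psi=H_{s-\sigma}(x,\cdot)$. The quantity $\frac12\int(\psi X\phi-\phi X\psi)$ tends to $\frac12\dv(K_sX)(x)$ as $\sigma\to s$, and to the negative of this as $\sigma\to0$. Differentiating it in $\sigma$ and integrating by parts, we obtain
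\[\dv(K_sX)(x)=\int_0^s\!\!\int\Big(2B(\nabla\phi,\nabla\psi)-\frac12\tr B\,\Delta(\phi\psi)\Big)dz\,d\sigma.\]
Multiply by $w(x)$, where $w=u/K_s$, and integrate in $x$. We do this first with $\sigma$ in a compact subinterval of $(0,s)$; the bounds below justify the passage to the limit. The result is the required identity, with $W=W_0+W_1$ corresponding to the decomposition $w(x)=w(z)+(w(x)-w(z))$. By the semigroup property,
\[W_0=P-\frac{s\Delta K_s}{2K_s}\,g=P-\frac12(\tr P-\kappa)\,g.\]
Put $d=d(x,z)$ and $D=d(o,z)/\sqrt t$. By \eqref{gauss} and the symmetry $\sigma\leftrightarrow s-\sigma$,
\begin{gather*}
|W_1(z)|\le C\int_0^{s/2}\Big(\int\Big|\frac{w(x)}{w(z)}-1\Big|\frac{e^{-d^2/6\sigma}}{V(z,\sqrt\sigma)}\,dx\Big)\frac{d\sigma}\sigma,\\
\Big|\log\frac{w(x)}{w(z)}\Big|\le C\Big(\frac d{\sqrt s}+\frac{Dd}{\sqrt t}+\frac{d^2}t\Big).
\end{gather*}
Since $s\le c_0t$, the inner integral is at most $C\sqrt{\sigma/s}\,(1+D)e^{Cc_0D^2}$. So for small $c_0$ the tensor $W$ is bounded in $L^4(\nu_t)$, uniformly in $t$ and $a$. The field $X=-2t\nabla\log u$ has linear growth, and $B\in L^2(\nu_t)$ for almost every $t$. The identity therefore extends to this field by a cutoff argument.

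Suppose that $(M,s^{-1/2}d,z)$ converges to a Euclidean space, that $D$ is bounded, and that $s/t\to0$. Then $w(x)/w(z)\to1$ uniformly for bounded $d/\sqrt s$. Dominated convergence gives $W_1(z)\to0$. By Claim 2, $W_1\to0$ in probability. Together with \eqref{proj} and the $L^4$ bound, this proves the claim.\qed

\begin{proof}[Proof of Proposition \ref{entropy}]
Let $\mathcal M_a(\tau)=\int\log(K_s/u)\,d\nu_t$, where $s=c_0t^a$. By \eqref{gauss}, $\mathcal M_a(\log R)=\mathcal N(R,a)+O(1)$, and $\mathcal M_a(0)=O(1)$. From $\partial_\tau u=-\dv(uX)$ and Claim 3,
\[\mathcal M_a'=\int(X\log K_s+\dv X-a\kappa)\,d\nu_t=\int\langle B-ag,\bar P\rangle\,d\nu_t+\mathcal E_a.\]
By Claim 3 and \eqref{proj}, the error satisfies $\int_q^1|\mathcal E_a|\,da\le o(1)(1+\|B\|_{L^2(\nu_t)})$ as $t\to\infty$. By Claim 1 its integral over $0\le\tau\le\log R$ is $o(\log R)$.

Since $0\le\bar P\le g$, we have $\langle B-ag,\bar P\rangle\le\tr(B-ag)_+$. Moreover
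\[2\int_q^1\tr(B-ag)_+\,da\le|B-qg|^2=|B|^2-2q\tr B+nq^2.\]
Integrating with respect to $\nu_t$ and $\tau$, and using Claim 1, gives the proposition.
\end{proof}

\end{document}
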